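# Slow collisions of composite solitary waves: exact dynamics for all times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study collisions of the lumps that make up the composite kinks of an $N$-component sextic scalar field model on the line. Every scattering geodesic of the kink moduli space is followed, for all times, by an exact solution of the field equations. At speeds of order $\varepsilon$ the radiation produced is at most $e^{-c/\varepsilon}$, for any number of lumps and any masses. In the two-component model the outcome is computed for every coupling.

## 1 Introduction

A kink of a theory with several scalar fields may consist of lumps that exert no static force on each other. Manton's principle [1] predicts that such lumps move, at low speed, along geodesics of the space of static solutions. The principle has been applied to domain walls in several models [2, 3].

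Alonso Izquierdo, González León, de la Torre Mayado and Mateos Guilarte [4] considered a two-component deformation of the Chern–Simons–Higgs potential, with a coupling $\sigma$. They asked whether the full wave equations have solutions that change their shape. For $\sigma^2=\frac12$ they computed the metric on the family of stable double kinks, and found geodesics along which two lumps merge and rebound. A three-component version was taken up in [5]. In these works Manton's principle is assumed, and its error is not estimated.

The principle was first justified by Stuart [6], for vortices and monopoles, on time intervals of the order of the inverse speed. For kinks of one scalar field, Chen and Jendrej [7] constructed the solutions that are pure multi-kinks in one time direction. The strongest result we know on a slow, non-integrable kink collision is due to Moutinho [8]. It concerns two mirror-image kinks of the $\phi^6$ model with small speed $v$, and bounds the radiation and the change of speed by $v^k$, for every $k$ and all later times. The reflection symmetry makes the momentum of a half-line monotone, and this is what controls the remote future.

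Here we answer the question of [4] for the stable kinks, for every $\sigma$ and in the extension of the model to $N$ components. We prove that, along any scattering geodesic:

1. the geodesic approximation holds on the whole time axis, with relative error $O(\varepsilon^2)$;
2. the radiation is at most $e^{-c/\varepsilon}$, and remains so forever.

The number of lumps and their masses are arbitrary, and no symmetry is imposed. For $N=2$ every slow collision is covered, and we compute the final velocities and positions. For $N\ge3$ the scattering geodesics form a non-empty open set, which we do not characterize completely. We prove no lower bound on the radiation, and we do not treat the unstable quadruple kinks of [4].

The proof uses several known ideas. Exponentially accurate slow manifolds go back to Neishtadt and MacKay; see [9], where stability is obtained for times of order $\varepsilon^{-2}$. Localized energy and momentum are used as by Martel, Merle and Tsai [10] and in [7]. Our optimization over the place where two lumps are separated is similar in spirit to Graf's construction in $N$-body scattering [11].

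In Section 2 we define the model. Section 3 describes its kinks and their linear stability, and Section 4 deals with the geodesics. The main theorem is stated and proved in Section 5.

## 2 The model: $N$ coupled quintic Klein–Gordon equations

Fix $N\geq 2$ and $0=\lambda_0<\lambda_1<\dots<\lambda_N$. Put $d_j=\lambda_j-\lambda_{j-1}$ and $\Lambda={\rm diag}(\lambda_1,\dots,\lambda_N)$. For $\phi\in\mathbb R^N$ let
$$
W=\tfrac12\,\phi\cdot\Lambda\phi-\tfrac14|\phi|^4,\qquad V=\tfrac12|\nabla W|^2=\tfrac12\sum_j\phi_j^2\,(\lambda_j-|\phi|^2)^2 .
$$
The field equations are
$$
\phi_{tt}+F(\phi)=0,\qquad F(\phi)=-\phi_{xx}+\nabla V(\phi). \tag{1}
$$
The model of [4] is the case $N=2$, $\lambda_1=1-\sigma^2$, $\lambda_2=1$, with the two components exchanged.

The vacua are $\bar\phi^0=0$ and $\pm\bar\phi^j=\pm\sqrt{\lambda_j}\,e_j$. All are non-degenerate minima of $V$. For $N=2$ they are the points $O$, $B_\pm$, $A_\pm$ of [4].

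We work in the sector joining $\bar\phi^0$ to $\bar\phi^N$. We write $\vec\phi=(\phi,\phi_t)$, and $\|\cdot\|$ is the norm of $H^1\times L^2$. The $L^2$ product $\langle\cdot,\cdot\rangle$ is extended bilinearly to complex functions. Since $V\geq0$ is a polynomial, the usual local theory and conservation of energy make all solutions in this sector global.

The densities of energy, momentum and stress are
$$
\mathfrak e=\tfrac12(|\phi_t|^2+|\phi_x|^2)+V,\qquad \mathfrak p=-\phi_t\cdot\phi_x,\qquad \mathfrak s=\mathfrak e-2V .
$$
They satisfy
$$
\mathfrak e_t+\mathfrak p_x=0,\qquad \mathfrak p_t+\mathfrak s_x=0. \tag{2}
$$
For $|v|<1$ and $\gamma=\gamma(v)=(1-v^2)^{-1/2}$, expanding the squares gives the Bogomol'nyi identity in a moving frame:
$$
\gamma(\mathfrak e-v\mathfrak p)=\frac\gamma2\Big(|\phi_t+v\phi_x|^2+|\gamma^{-1}\phi_x-\nabla W|^2\Big)+\partial_xW(\phi). \tag{3}
$$

Below, $c$, $C$ and $\mu$ are positive constants, independent of $\varepsilon$ and of time, that may change from line to line.

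## 3 The variety of composite kinks

### 3.1 Basic and composite solitary waves

The first-order system $\phi'=\nabla W=(\Lambda-|\phi|^2)\phi$ is Oja's flow [12], which is solved by normalizing a linear flow. It has the family of kinks
$$
\Phi(x;y)=\frac1{\sqrt\tau}\sum_{j=1}^Ny_je^{\lambda_jx}\bar\phi^j,\qquad \tau=\sum_{k=0}^Ny_k^2e^{2\lambda_kx},\qquad y_0=1, \tag{4}
$$
with $y$ in the moduli space $\mathcal M=\mathbb R^{N-1}\times(0,\infty)$. For $N=2$ these are, up to $x\to-x$, the double kinks of [4].

The weights $\pi_k=y_k^2e^{2\lambda_kx}/\tau$ add up to one. They obey
$$
r:=|\Phi|^2=\sum_k\lambda_k\pi_k,\qquad \pi_k'=2(\lambda_k-r)\pi_k,\qquad r'=2\sum_{k=0}^N\pi_k(\lambda_k-r)^2 . \tag{5}
$$

Choose signs $\varsigma=(\varsigma_1,\dots,\varsigma_{N-1})$ and set $\varsigma_0=\varsigma_N=1$. The basic kinks and their masses are
$$
K_j(x)=\frac{\varsigma_{j-1}\bar\phi^{j-1}+\varsigma_j\bar\phi^je^{d_jx}}{\sqrt{1+e^{2d_jx}}},\qquad m_j=\|K_j'\|_{L^2}^2=\frac{\lambda_j^2-\lambda_{j-1}^2}4 .
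$$
Any $N$ positive masses occur for a suitable $\Lambda$. Their sum is $M=\lambda_N^2/4$.

On the chamber of $\mathcal M$ where $y_j$ has the sign $\varsigma_j$, we use the coordinates $X$ and the smallest gap $L$ defined by
$$
y_j=\varsigma_j\exp\Big(-\sum_{k\le j}d_kX_k\Big),\qquad L=\min_j\,(X_{j+1}-X_j).
$$
A train of boosted basic kinks is
$$
S^\varsigma(X,v)=\sum_j\Big[K_j\big(\gamma(v_j)(x-X_j)\big)-K_j(-\infty)\Big],\qquad \vec S=(S,\;v\cdot\partial_XS).
$$
For $L\ge L_0$, with $L_0$ large, and for small $v$,
$$
\|\Phi(X)-S(X,0)\|_{H^2}+\|(v\cdot\partial_X)^2S+F(S)\|_{L^2}\le Ce^{-\mu L}. \tag{6}
$$
To see this, let $X_j$ be the centre closest to $x$. The terms of (4) with indices other than $j-1$ and $j$ have relative size $O(e^{-\mu(L+|x-X_j|)})$. The kinks $K_i$, $i\neq j$, differ from their limits by the same amount. Each boosted kink solves (1), so (6) follows by integration.

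Each $K_j$ is holomorphic, with exponential tails, in a region $|{\rm Im}\,x|<c(1+|{\rm Re}\,x|)$. Hence (6) persists for complex $X$ and $v$ with ${\rm Im}\,X$ and $v$ small. By Cauchy's estimates it also holds for derivatives in $X$ and $v$.

### 3.2 Stability: a spectral gap on the whole moduli space

The Hessian at a kink factorizes:
$$
H=-\partial_x^2+V''(\Phi)=D^*D,\qquad D=\partial_x-W''(\Phi).
$$
The $N$ functions $\partial_{y_j}\Phi$ are independent, square integrable solutions of the first-order system $D\eta=0$. They therefore span $\ker H$.

Since $W''(\Phi)=\Lambda-r-2\Phi\Phi^T$ and $\Phi'=(\Lambda-r)\Phi$, the supersymmetric partner of $H$ is
$$
DD^*=-\partial_x^2+W''(\Phi)^2-\partial_xW''(\Phi)=-\partial_x^2+(\Lambda-r)^2+r'+4r\,\Phi\Phi^T .
$$
By (5), the three terms of this potential are non-negative. Their sum is a continuous function of $\Phi$ on the compact ellipsoid $\Phi\cdot\Lambda^{-1}\Phi\le1$.

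The sum is in fact positive definite. If it annihilates a vector $\xi\ne0$, then $r'=0$, so $\Phi=\pm\bar\phi^k$ for some $k$. The first term then forces $\xi_i=0$ for $i\ne k$. If $k\geq1$, the last term forces $\xi_k=0$. Thus $\xi=0$, a contradiction.

By compactness $DD^*\ge c$, uniformly on $\mathcal M$. The operators $D^*D$ and $DD^*$ have the same non-zero spectrum, and $V''(\Phi)$ is uniformly bounded. Therefore
$$
\langle H\eta,\eta\rangle=\|D\eta\|_{L^2}^2\ge c\|\eta\|_{H^1}^2\qquad\text{for }\eta\perp\ker H, \tag{7}
$$
with one constant $c$ for all kinks.

## 4 Adiabatic motion of the lumps

In any coordinates $z$ on $\mathcal M$, Manton's metric is $g=\langle\Phi_z\,dz,\Phi_z\,dz\rangle$. Put $\ell_k=d\log|y_k|$ and $\bar\ell=\sum\pi_k\ell_k$. Then (4) gives
$$
g=\int\sum_k\lambda_k\pi_k(\ell_k-\bar\ell)^2\,dx .
$$
The function $\sum\pi_k(\ell_k-\bar\ell)^2$ vanishes at $x=\pm\infty$, and its derivative is $2\sum(\lambda_k-r)\pi_k(\ell_k-\bar\ell)^2$. So $\lambda_k$ may be replaced by $r$ in the integral. The mean of the two expressions is
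$$
g=\frac12\sum_{0\le i<k\le N}(\lambda_i+\lambda_k)\,I_{ik}\,(\ell_i-\ell_k)^2,\qquad I_{ik}=\int\pi_i\pi_k\,dx. \tag{8}
$$

For separated lumps, (6) gives $g=\sum m_j\,dX_j^2+O(e^{-\mu L})$, with Christoffel symbols $O(e^{-\mu L})$.

We call $z(s)$ a *scattering geodesic* if it lies in a chamber $\varsigma^\pm$ as $s\to\pm\infty$, with
$$
X(s)=X^\pm+u^\pm s+o(1),\qquad u_1^->\dots>u_N^-,\qquad u_1^+<\dots<u_N^+ .
$$
The forces decay exponentially along such asymptotes. Hence the incoming data $(\varsigma^-,X^-,u^-)$ determine the geodesic, and being a scattering geodesic is an open condition on these data.

### 4.1 Double solitary waves for every coupling

Let $N=2$, and write $y_1=be^{-\lambda_1a}$, $y_2=e^{-\lambda_2a}$. With $R=X_2-X_1$ we have
$$
a=\frac{d_1X_1+d_2X_2}{\lambda_2},\qquad |b|=e^{d_1d_2R/\lambda_2}.
$$
The metric is invariant under translations of $a$ and under $b\to-b$. As observed in [4], it is flat. Explicitly,
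$$
g=M\,dA^2+d\rho^2,\qquad A=a+\int_0^b\frac{g_{ab}}M\,db,\qquad \rho=\int_0^b\sqrt{g_{bb}-\frac{g_{ab}^2}M}\;db, \tag{9}
$$
where $A$ is even in $b$ and $\rho$ is odd.

To compute it, define
$$
J=2\lambda_2I_{02}=\int_0^\infty\frac{d\xi}{(1+\xi+b^2\xi^{\lambda_1/\lambda_2})^2}.
$$
Integrating the equations (5) for $\pi_0$ and $\pi_2$ gives $2d_1I_{01}=2d_2I_{12}=1-J$. Thus (8) becomes
$$
g=(1-J)\,(m_1dX_1^2+m_2dX_2^2)+JM\,da^2 .
$$
The centre of mass $(m_1X_1+m_2X_2)/M$ equals $a+d_1d_2R/\lambda_2^2$. Completing the square, we find
$$
d\rho^2=\frac{m_1m_2}M\,(1-J)\Big(1+\frac{d_2}{\lambda_1+\lambda_2}J\Big)\,dR^2 .
$$

We have $1-J=O(b^2)$ as $b\to0$. Also $J=O(1/|b|)$ as $|b|\to\infty$, because the bracket in the integrand is at least $(1+\xi)^{3/4}(b^2\xi^{\lambda_1/\lambda_2})^{1/4}$. So, for large $R$, $A$ is the centre of mass up to a constant and an error $o(1)$. Likewise $|\rho|=\sqrt{m_1m_2/M}\,(R-R_0)+o(1)$, where
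$$
R_0=\int_{-\infty}^\infty\left[\mathbf 1_{R>0}-\sqrt{(1-J)\Big(1+\frac{d_2}{\lambda_1+\lambda_2}J\Big)}\;\right]dR . \tag{10}
$$

Geodesics are straight lines in the $(A,\rho)$ plane. Hence all incoming data give scattering geodesics. The centre of mass has the same asymptote at both ends, and
$$
\varsigma^+=-\varsigma^-,\qquad u_2^+-u_1^+=u_1^--u_2^-,\qquad X_2^+-X_1^+=2R_0-(X_2^--X_1^-). \tag{11}
$$
The lumps rebound like hard rods with contact distance $R_0$.

### 4.2 Scattering of $N$ lumps

Scattering geodesics exist for every $N$ and all masses. Consider $N$ hard points on the line with masses $m_j$ and incoming asymptote $X^-+u^-s$. They collide only finitely many times [13]. For almost all $(X^-,u^-)$ the collisions are binary, occur at distinct times, and leave distinct final velocities, since the exceptions satisfy one of countably many non-trivial algebraic equations.

For such data and large $\varkappa$, the geodesic with incoming data $(\varsigma^-,\varkappa X^-,u^-)$ is a scattering geodesic. To prove it, fix a large $L_1$ and follow the motion one collision at a time.

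- While all gaps exceed $L_1$, a gap that is not of order $\varkappa$ opens or closes at a rate bounded below. The velocities then change by $O(e^{-\mu L_1})+O(\varkappa e^{-c\varkappa})$.
- When one gap reaches $L_1$, the others are of order $\varkappa$. By the argument for (6), the metric converges with its derivatives, as $\varkappa\to\infty$, to the product of a Euclidean metric and the metric of the colliding pair. The latter has the translation and reflection symmetries that led to (9). The pair therefore regains the distance $L_1$ in a time bounded independently of $\varkappa$, with the hard-point velocities up to $O(e^{-\mu L_1})+o(1)$.

The resulting errors in position are a small fraction of $\varkappa$, so the order of the collisions is unchanged. Letting $\varkappa\to\infty$ and then $L_1\to\infty$, we see that $u^+$ tends to the final velocities of the hard points.

## 5 Exact motion of non-linear waves

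**Theorem.** *Let $z(s)$ be a scattering geodesic with data $(\varsigma^\pm,X^\pm,u^\pm)$. There are $c,C,\varepsilon_0>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$.*

1. *Equation (1) has exactly one solution $\phi$ for which $\|\vec\phi(t)-\vec S^{\varsigma^-}(X^-+\varepsilon u^-t,\varepsilon u^-)\|$ tends to zero exponentially as $t\to-\infty$.*

2. *For every $t\in\mathbb R$,*
$$
\|\phi(t)-\Phi(z(\varepsilon t))\|_{H^1}+\frac1\varepsilon\|\phi_t(t)-\partial_t\Phi(z(\varepsilon t))\|_{L^2}\le C\varepsilon^2\big(1+\varepsilon\max(t,0)\big).
$$

3. *There are $X_\varepsilon^+=X^++O(\varepsilon^2)$, $v^+=\varepsilon u^++O(\varepsilon^3)$ and a continuous, piecewise $C^1$ curve $q(t)\in\mathbb R^N$ such that, for all $t\ge C/\varepsilon^2$,*
$$
\|\vec\phi(t)-\vec S^{\varsigma^+}(q(t),v^+)\|+|\dot q(t)-v^+|\le e^{-c/\varepsilon}.
$$
*Moreover, $q(t)=X_\varepsilon^++v^+t$ for $t\le e^{c/\varepsilon}$.*

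4. *The sums $\sum m_j\gamma(v_j^+)$ and $\sum m_j\gamma(v_j^+)v_j^+$ differ from the incoming energy and momentum by at most $e^{-c/\varepsilon}$.*

The proof occupies Sections 5.1–5.4.

### 5.1 An almost invariant manifold

Let $s=\varepsilon t$, and denote points of $T\mathcal M$ by $(z,p)$, with $p=dz/ds$. We work on the union of a compact set, in the coordinates $y$, and of the *ends* $\{L\ge L_0,\ |p|\le C\}$ of the chambers, in the coordinates $X$. These sets are taken large enough to contain a uniform neighbourhood of the given geodesic. Outside the ends, $e^{-\mu L}$ is to be read as $1$.

We look for a pair $f=(\alpha,h)$ of functions of $(z,p)$, with values in $\mathbb R^N\times H^2$. The moduli will obey $z''=\alpha(z,z')$, and the field will be $\Theta=\Phi+\varepsilon^2h$. With $\mathcal X=p\cdot\partial_z+\alpha\cdot\partial_p$, the error in (1) is
$$
\mathcal R(f)=\varepsilon^2\mathcal X^2\Theta+F(\Theta)=\varepsilon^2\Big[\Phi_z\alpha+Hh+\Phi_{zz}[p,p]+\varepsilon^2\mathcal G(f)\Big],
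$$
$$
\mathcal G(f)=\mathcal X^2h+\varepsilon^{-4}\Big[\nabla V(\Phi+\varepsilon^2h)-\nabla V(\Phi)-\varepsilon^2V''(\Phi)h\Big].
$$
The function $\mathcal G$ is a polynomial in $\varepsilon^2$, $f$ and the first two derivatives of $f$.

By (7), the operator
$$
\mathcal L(\alpha,h)=\big(\Phi_z\alpha+Hh,\ \langle\Phi_z,h\rangle\big),\qquad \mathcal L:\mathbb C^N\times H^2\to L^2\times\mathbb C^N,
$$
has a uniformly bounded inverse for real $z$. By (4) and (6), $\Phi_z$ and $\mathcal L$ are holomorphic and uniformly bounded on polydiscs of a fixed radius $4r_0<1$ about the points of our set. A Neumann series gives the same for $\mathcal L^{-1}$, if $r_0$ is small. Define
$$
\mathcal Tf=-\mathcal L^{-1}\big(\Phi_{zz}[p,p]+\varepsilon^2\mathcal G(f),0\big),\qquad f_0=-\mathcal L^{-1}\big(\Phi_{zz}[p,p],0\big),\qquad f_{k+1}=\mathcal Tf_k .
$$
Then $z''=\alpha_0$ is the geodesic equation, and
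$$
\mathcal L(f-\mathcal Tf)=\big(\varepsilon^{-2}\mathcal R(f),\ \langle\Phi_z,h\rangle\big). \tag{12}
$$
The iteration does not depend on the coordinates, because $\Phi_z\alpha+\Phi_{zz}[p,p]=\mathcal X^2\Phi$. We may therefore estimate it on one polydisc at a time.

*Optimal truncation.* Let $|f|_r$ be the supremum of $f$ and its first two derivatives on the polydisc of radius $r$. Fix a large $C_0$. If $|f|_r,|\tilde f|_r\le C_0$ and $0<r_1<r\le3r_0$, Cauchy's estimates give
$$
|\mathcal Tf-\mathcal T\tilde f|_{r-r_1}\le C_1(\varepsilon/r_1)^2\,|f-\tilde f|_r . \tag{13}
$$
Choose $r_1=\sqrt{2C_1}\,\varepsilon$ and $n=\lfloor r_0/r_1\rfloor$. We start from $|f_1-f_0|_{2r_0}\le C\varepsilon^2$. By induction,
$$
|f_{k+1}-f_k|_{2r_0-kr_1}\le C2^{-k}\varepsilon^2\qquad(k\le n).
$$
The bound $C_0$ is respected at each step, since the iterates stay within $2C\varepsilon^2$ of $f_0$. By (12), $\mathcal R(f_n)=O(e^{-c/\varepsilon})$ on the polydisc of radius $r_0$.

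*Separated lumps.* We now compare $f_n$ with the boosted train. Let $\theta_j(v_j)=O(v_j^2)$ be the solution of
$$
\big\langle K_j(\gamma(v_j)(\cdot-\theta_j))-K_j,\ K_j'\big\rangle=0 .
$$
It exists and is holomorphic in $v_j^2$, because the $\theta_j$-derivative at the origin is $-m_j$. In the ends put
$$
f_*=(0,h_*),\qquad h_*=\varepsilon^{-2}\big[S(X+\theta(\varepsilon p),\varepsilon p)-S(X,0)\big].
$$
This is holomorphic and uniformly bounded, and we take $C_0$ larger than its bound.

By the choice of $\theta$ and by (6), $\langle\Phi_z,h_*\rangle=O(e^{-\mu L})$. Also $\mathcal R(f_*)=O(e^{-\mu L})$ for $\varepsilon$ in a fixed complex disc. Since $\mathcal R(f_*)$ is even in $\varepsilon$ and vanishes at $\varepsilon=0$, it is $O(\varepsilon^2e^{-\mu L})$.

Thus (12) gives $|f_*-\mathcal Tf_*|_{2r_0}\le Ce^{-\mu L}$. By (13),
$$
|f_{k+1}-f_*|_{2r_0-(k+1)r_1}\le\tfrac12|f_k-f_*|_{2r_0-kr_1}+Ce^{-\mu L},
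$$
and so $|f_n-f_*|_{r_0}\le C(e^{-c/\varepsilon}+e^{-\mu L})$.

*Gluing.* Let $\chi_0$ be a smooth step, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. At real points define
$$
f=f_n+\chi\,(f_*-f_n),\qquad \chi=\prod_j\chi_0(X_{j+1}-X_j-1/\varepsilon),
$$
with $\chi=0$ outside the ends. From now on $\alpha$, $h$, $\mathcal X$, $\Theta$ and $\mathcal R$ refer to this $f$.

On the support of $\chi$ we have $f_*-f_n=O(e^{-c/\varepsilon})$. For $L\ge1/\varepsilon+1$ we have $f=f_*$, so that $\alpha=0$. After decreasing $c$ and $\mu$, we obtain
$$
\mathcal R=O(\delta e^{-\mu L}),\qquad f-f_0=O(\varepsilon^2),\qquad f-f_*=O(e^{-\mu L})\ \text{ in the ends}, \tag{14}
$$
where $\delta=e^{-c/\varepsilon}$ is fixed from here on. The same bounds hold for any fixed number of derivatives.

We shall also need
$$
|\alpha-\alpha_0|\le C\varepsilon^2e^{-\mu L/2}. \tag{15}
$$
Using (13) with a loss of radius $r_0/2$ gives $f_n-f_1=O(\varepsilon^4)$. Hence $\alpha=\alpha_0+\varepsilon^2\hat\alpha+O(\varepsilon^4)$, with $\hat\alpha$ independent of $\varepsilon$. Both $\alpha$ and $\alpha_0$ are $O(e^{-\mu L})$, so
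$$
|\hat\alpha|\le C(\varepsilon^2+\varepsilon^{-2}e^{-\mu L})
$$
for every small $\varepsilon$. Choosing $\varepsilon^2=ce^{-\mu L/2}$ shows that $\hat\alpha=O(e^{-\mu L/2})$. Now (15) follows from $\min(\varepsilon^4,e^{-\mu L})\le\varepsilon^2e^{-\mu L/2}$.

*The corrected geodesic.* Let $z_\varepsilon(s)$ be the solution of $z''=\alpha(z,z')$ that equals $X^--\theta(\varepsilon u^-)+u^-s$ for very negative $s$. Write $\langle s\rangle=1+|s|$. As long as $\Delta=z_\varepsilon-z$ satisfies $|\Delta|/\langle s\rangle+|\Delta'|\le c$, (14) and (15) give
$$
|\Delta''|\le Ce^{-\mu|s|}\big(|\Delta|+|\Delta'|+\varepsilon^2\big).
$$
Since $\langle s\rangle e^{-\mu|s|}$ is integrable, Gronwall's lemma yields, for all $s$,
$$
|\Delta'|\le C\varepsilon^2,\qquad|\Delta|\le C\varepsilon^2(1+\max(s,0)). \tag{16}
$$
For $s\ge C/\varepsilon$ the motion is exactly free. There we define $v^+=\varepsilon z_\varepsilon'$, and $X^+_\varepsilon$ by $z_\varepsilon(\varepsilon t)+\theta(v^+)=X_\varepsilon^++v^+t$. By (16) they have the size stated in the theorem.

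Put $\vec\Theta=(\Theta,\varepsilon\mathcal X\Theta)$, and let $\vec\phi^{\,\rm ap}(t)$ be its value at $(z_\varepsilon,z_\varepsilon')(\varepsilon t)$. This field solves (1) up to an error $O(\delta e^{-\mu|s|})$ in $L^2$. With $X_\varepsilon^-=X^-$ and $v^-=\varepsilon u^-$,
$$
\|\vec\phi^{\,\rm ap}(t)-\vec S^{\varsigma^\pm}(X_\varepsilon^\pm+v^\pm t,v^\pm)\|\le Ce^{-\mu|s|}\qquad(\pm s\ge C/\varepsilon). \tag{17}
$$

### 5.2 Fluctuations around the slow motion

Let $H(t)=-\partial_x^2+V''(\phi^{\rm ap}(t))$. Write $\xi_{tt}+H(t)\xi=0$ as $\partial_t\vec\xi=\mathcal A(t)\vec\xi$, and let $U(t,t')$ be its propagator. We show that it grows at most polynomially:
$$
\|U(t,t')\|\le C\varepsilon^{-1}\langle\varepsilon t\rangle^C\langle\varepsilon t'\rangle^C. \tag{18}
$$
The propagator preserves the form $\omega(\vec\xi,\vec\eta)=\langle\xi_1,\eta_2\rangle-\langle\xi_2,\eta_1\rangle$.

*Tangent fluctuations.* Let $Z(s)$, with $Z(0)=1$, be the fundamental matrix of the linearization of $z''=\alpha$ along $z_\varepsilon$. As $d\alpha=O(e^{-\mu|s|})$, both $Z$ and $Z^{-1}$ are $O(\langle s\rangle^C)$.

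Let $\vec Y_1,\dots,\vec Y_{2N}$ be the columns of $d\vec\Theta\,Z$. Differentiating the definition of $\mathcal R$ gives
$$
(\partial_t-\mathcal A)\vec Y_i=(0,\,d\mathcal R\,Ze_i)=O\big(\delta\langle s\rangle^Ce^{-\mu|s|}\big). \tag{19}
$$
The pull-back of $\omega$ by $\vec\Theta$ has, in the coordinates $(z,p)$, the matrix
$$
\varepsilon\begin{pmatrix}O(1)&g\\-g&0\end{pmatrix}+O(\varepsilon^3).
$$
So the matrix $\omega(\vec Y_i,\vec Y_k)$ has an inverse of size $O(\varepsilon^{-1}\langle s\rangle^C)$.

A solution of the linear equation can therefore be decomposed as
$$
\vec\xi=\sum_ia_i\vec Y_i+\vec\eta,\qquad\omega(\vec\eta,\vec Y_k)=0\ \text{ for all }k .
$$
Differentiating the orthogonality conditions and using (19), we get
$$
|\dot a|+\|(\partial_t-\mathcal A)\vec\eta\|\le C\varepsilon^{-1}\delta\langle s\rangle^Ce^{-\mu|s|}\big(|a|+\|\vec\eta\|\big). \tag{20}
$$

*Orthogonal fluctuations.* Choose smooth functions $B_\pm$, with compact support and uniformly bounded derivatives, equal to $v_j^\pm/\varepsilon$ on a fixed neighbourhood of $u_j^\pm$. For $\pm s>0$ define the velocity field
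$$
B(t,x)=\varepsilon\chi_0(|s|-1)B_\pm(x/s).
$$
For large $|s|$ it equals $v_j^\pm$ within a distance $c|s|$ of the $j$-th lump. The velocity of that lump is $v_j^\pm+O(\varepsilon e^{-\mu|s|})$. By (6) and (14),
$$
|B|\le C\varepsilon,\qquad|B_t|+|B_x|+|(\partial_t+B\partial_x)\phi^{\rm ap}|\le C\varepsilon/\langle s\rangle. \tag{21}
$$
Consider
$$
\mathcal E=\tfrac12\|\eta_2\|_{L^2}^2+\tfrac12\langle H(t)\eta_1,\eta_1\rangle+\int B\,\eta_2\cdot\partial_x\eta_1\,dx .
$$
The vector $\vec\eta$ is $\omega$-orthogonal to $\partial_p\vec\Theta=(O(\varepsilon^2),\ \varepsilon\Phi_z+O(\varepsilon^3))$. Hence $|\langle\eta_1,\Phi_z\rangle|\le C\varepsilon\|\vec\eta\|$. Since $H(t)=H+O(\varepsilon^2)$, (7) shows that $\mathcal E$ is comparable to $\|\vec\eta\|^2$.

Apart from the contribution of the source in (20), the derivative $d\mathcal E/dt$ equals
$$
\int\Big\{\tfrac12\,\eta_1\cdot\big[(\partial_t+B\partial_x)V''\big]\eta_1+B_t\,\eta_2\cdot\partial_x\eta_1-\tfrac12B_x\big(|\eta_2|^2+|\partial_x\eta_1|^2-\eta_1\cdot V''\eta_1\big)\Big\}dx,
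$$
with $V''$ evaluated at $\phi^{\rm ap}$. By (20) and (21), $\mathcal N=|a|+\mathcal E^{1/2}$ satisfies
$$
\Big|\frac{d\mathcal N}{ds}\Big|\le C\Big(\frac1{\langle s\rangle}+\varepsilon^{-2}\delta\langle s\rangle^Ce^{-\mu|s|}\Big)\mathcal N .
$$
The first term gives polynomial growth, and the second has a small integral. Finally, $\|\vec\xi\|\le C\langle s\rangle^C\mathcal N$ and $\mathcal N\le C\varepsilon^{-1}\langle s\rangle^C\|\vec\xi\|$. This proves (18).

### 5.3 Evolution through the collision

We seek $\phi=\phi^{\rm ap}+\xi$ with
$$
\vec\xi(t)=-\int_{-\infty}^tU(t,t')\Big(0,\ \mathcal R+\nabla V(\phi^{\rm ap}+\xi)-\nabla V(\phi^{\rm ap})-V''(\phi^{\rm ap})\xi\Big)dt'. \tag{22}
$$
Set $T=\delta^{-\vartheta}$, with $0<\vartheta<1$. Consider the continuous curves that satisfy
$$
\|\vec\xi(t)\|\le\delta^{1/2}e^{\mu\min(s,0)/2}\qquad(t\le T). \tag{23}
$$
The non-linear term in (22) is at least quadratic, and $H^1\subset L^\infty$. By (18), the right side of (22) is bounded by $C\varepsilon^{-2}T^C\delta\,e^{\mu\min(s,0)/2}$. Its Lipschitz constant in the weighted norm is at most $C\varepsilon^{-2}T^C\delta^{1/2}$.

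For a fixed small $\vartheta$ we thus have a contraction. Its fixed point is a solution of (1) that obeys (23), and it extends to all times. By (17) it has the incoming asymptote required in part 1.

Any other solution as in part 1 also satisfies (22), because $U$ grows only polynomially. Suppose both remainders are $O(e^{\kappa t})$, with $\kappa>0$. Then the supremum over $t\le t_0$ of $e^{-\kappa t}$ times the norm of their difference is bounded by itself times a factor that tends to zero as $t_0\to-\infty$. The two solutions therefore coincide.

This proves part 1. Estimates (16), (17) and (23) prove parts 2 and 3 for $t\le T$. Part 4 follows by evaluating the conserved energy and momentum at $t=-\infty$ and at $t=T$.

### 5.4 Stability in the remote future

Write $v=v^+$, $\gamma_j=\gamma(v_j)$, $S=S^{\varsigma^+}$ and $\delta_1=T^{-1/9}$. At time $T$ the solution is within $2\delta^{1/2}$ of $\vec S(X_\varepsilon^++vT,v)$. While it stays close to a train, the implicit function theorem gives
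$$
\vec\phi(t)=\vec S(q(t),v)+\vec\eta(t),\qquad\langle\eta_1,\partial_{X_j}S\rangle=0 .
$$
Let $[T,T_*)$ be the maximal interval on which $\|\vec\eta\|<\delta_1$. We shall show that $T_*=\infty$.

We have $\partial_t\eta_1=\eta_2+(v-\dot q)\cdot\partial_XS$. Differentiating the orthogonality conditions then gives $|\dot q-v|\le C\delta_1$. Thus $|q_j-v_jt|\le C+C\delta_1t$, which is much smaller than $\varepsilon t$. The gaps exceed $c\varepsilon t$, and all tail terms are $O(1/t)$, because $T$ is exponentially large.

*A Lyapunov functional.* Define
$$
\kappa_j=\gamma_{j+1}v_{j+1}-\gamma_jv_j,\qquad\beta_j=\frac{\gamma_{j+1}-\gamma_j}{\kappa_j}=\frac{v_j+v_{j+1}}2+O(\varepsilon^3).
$$
Note that $0<\kappa_j\le C\varepsilon$. Let $E_>(t,x)$ and $P_>(t,x)$ be the energy and momentum to the right of $x$, and put
$$
Q_j(t)=(P_>-\beta_jE_>)(t,\beta_jt).
$$
With $\beta_0=-\infty$ and $\beta_N=+\infty$, summation by parts gives
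$$
\mathcal F(t):=\sum_{j=1}^N\gamma_j\int_{\beta_{j-1}t}^{\beta_jt}(\mathfrak e-v_j\mathfrak p)\,dx-M={\rm const}-\sum_{j=1}^{N-1}\kappa_jQ_j(t). \tag{24}
$$
Apply (3) on each interval. The terms $\partial_xW$ add up exactly to $M$. Up to tails and to errors $O(\varepsilon)\|\vec\eta\|$ in $L^2$, the two squared expressions are $\eta_2$ and $D\eta_1$, where $D$ belongs to the kink $\Phi(q)$. The orthogonality conditions make $\eta_1$ almost orthogonal to $\ker D$. So (7) gives
$$
c\|\vec\eta\|^2-C/t\le\mathcal F(t)\le C\|\vec\eta\|^2+C/t. \tag{25}
$$

It remains to prove that
$$
Q_j(t)\ge Q_j(T)-C\big(\delta_1^2+T^{-1/4}\big). \tag{26}
$$
The flux of $Q_j$ has no sign, and averaging it over the whole gap leaves a cubic error whose bound, of order $1/t$, is not integrable. We shall instead cut the line at a place where the energy density is especially low.

*Choice of the cut.* By (2) there is a $C^1$ function $\Omega$ with $\Omega_t=P_>$ and $\Omega_x=-E_>$. Its second derivatives are
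$$
\Omega_{xx}=\mathfrak e,\qquad\Omega_{tx}=-\mathfrak p,\qquad\Omega_{tt}=\mathfrak s .
$$
Fix $j$, and put $\varphi=\phi-\varsigma_j^+\bar\phi^j$ and $I=|\varphi|^2/4$. For a small fixed $c_0$, the region $|x/t-\beta_j|\le2c_0\varepsilon$ is far from all lumps. It contains energy $O(\delta_1^2)$, and in it
$$
|\varphi|\le C\delta_1,\qquad I+|I_t|+|I_x|\le C\mathfrak e,\qquad E_>=E^0+O(\delta_1),\qquad E^0=\sum_{i>j}m_i\gamma_i .
$$

Let $w\ge0$ be smooth, supported in $[-1,1]$, with integral one. For a function $\Psi(t,x)$ write
$$
\overline\Psi(t,\beta)=\int w(\nu)\,\Psi(t,\beta t+\nu\sqrt t)\,d\nu .
$$
Define
$$
\Gamma(t,\beta)=\overline\Omega-(1-\beta^2)\overline I+t\Big[E^0(\beta-\beta_j)-\tfrac12(\beta-\beta_j)^2\Big],\qquad G(t)=\max_{|\beta-\beta_j|\le c_0\varepsilon}\Gamma(t,\beta).
$$
The smoothing and the field equations make $\Gamma$ twice continuously differentiable in $t$.

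We have $t^{-1}\partial_\beta\Gamma=-(\beta-\beta_j)+O(\delta_1)$. So any maximizer $\beta_*$ is within $C\delta_1$ of $\beta_j$, and
$$
\partial_t\Gamma(t,\beta_*)=Q_j-(\beta_*-\beta_j)(\overline{E_>}-E^0)-\tfrac12(\beta_*-\beta_j)^2+O(\delta_1^2)=Q_j+O(\delta_1^2). \tag{27}
$$

At a maximizer, the second difference of $\Gamma$ in $\beta$ with step $3/\sqrt t$ is non-positive. The bracket contributes $-9$ to it, and the term $\overline I$ contributes $O(1)$. The second difference of $\Omega$ at a point $x_0$, with step $3\sqrt t$, is
$$
\int\big(3\sqrt t-|x-x_0|\big)_+\,\mathfrak e\,dx .
$$
Hence $\sqrt t$ times the energy in the window $|x-\beta_*t|\le\sqrt t$ is bounded. Together with Sobolev's inequality, this gives
$$
\frac1{\sqrt t}\int_{|x-\beta_*t|\le\sqrt t}\mathfrak e\,dx\le\frac Ct,\qquad\sup_{|x-\beta_*t|\le\sqrt t}|\varphi|\le Ct^{-1/4}. \tag{28}
$$

*Almost convexity.* Freeze $\beta=\beta_*$, and let $\partial_\parallel=\partial_t+\beta\partial_x$ and $\partial_\perp=\partial_x+\beta\partial_t$. Direct computation from (1) gives
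$$
\partial_\parallel^2\Omega=\tfrac12\big(|\partial_\parallel\phi|^2+|\partial_\perp\phi|^2\big)-(1-\beta^2)V,
$$
$$
(\partial_\parallel^2-\partial_\perp^2)I=\tfrac12\big(|\partial_\parallel\phi|^2-|\partial_\perp\phi|^2\big)-\tfrac12(1-\beta^2)\,\varphi\cdot\nabla V .
$$
Subtract, and use $\partial_\perp=\beta\partial_\parallel+(1-\beta^2)\partial_x$. For $\Psi=\Omega-(1-\beta^2)I$ the result is
$$
\partial_\parallel^2\Psi=|\partial_\perp\phi|^2+(1-\beta^2)\Big\{\tfrac12\varphi\cdot\nabla V-V-\partial_x\big[2\beta\partial_\parallel I+(1-\beta^2)I_x\big]\Big\}.
$$
The quadratic terms cancel in $\frac12\varphi\cdot\nabla V-V$, which is therefore $O(|\varphi|\mathfrak e)$. By (28) its average is $O(t^{-5/4})$. In the last term we move $\partial_x$ onto $w$, which gains a factor $t^{-1/2}$, so its average is $O(t^{-3/2})$.

The widening of the window adds three terms:
$$
\partial_t^2\overline\Psi=\overline{\partial_\parallel^2\Psi}+\int w\Big[\frac\nu{\sqrt t}\,\partial_\parallel\Psi_x+\frac{\nu^2}{4t}\Psi_{xx}-\frac\nu{4t^{3/2}}\Psi_x\Big]d\nu .
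$$
They are $O(t^{-3/2})$. For $\Omega$ this follows from (28) and the boundedness of $\Omega_x$. For $I$ we first move one $x$-derivative of each second-order term onto the weight. Altogether,
$$
\partial_t^2\Gamma(t,\beta_*)>-C_2t^{-5/4}.
$$

Let $k'(t)=-4C_2t^{-1/4}$. At every time, $G+k$ is touched from below by the function $\Gamma(\cdot,\beta_*)+k$, whose second derivative there is positive. Thus $G+k$ minus an affine function never has an interior maximum, and $G+k$ is convex.

Consequently $G'(t_2)\ge G'(t_1)-4C_2T^{-1/4}$ for almost all $T<t_1<t_2<T_*$. Wherever $G'$ exists, it equals $\partial_t\Gamma(t,\beta_*)$. Since $Q_j$ is continuous, (27) now gives (26).

*End of the proof.* From (24), (25), (26) and $\kappa_j\le C\varepsilon$,
$$
\|\vec\eta(t)\|^2\le C\big(\delta+\varepsilon\delta_1^2+T^{-1/4}\big)\le\tfrac14\delta_1^2
$$
for small $\varepsilon$. Here we used $\delta\le T^{-1}$ and $\delta_1^2=T^{-2/9}$. Hence $T_*=\infty$.

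We shift $q$ on $[T,\infty)$ by a constant $O(\delta^{1/2})$, so that it joins $X_\varepsilon^++v^+t$ continuously. As $\delta_1$ is exponentially small, part 3 follows. For $t\ge T$ we have $|q(t)-X(\varepsilon t)|\le C(\varepsilon^2+\varepsilon^3t)$, so part 2 follows from part 3 and (6). $\blacksquare$

### 5.5 Back to two components: the outcome of a collision

Return to the model of [4], with any $0<\sigma<1$. The lump joining $O$ to $B$ has mass $(1-\sigma^2)^2/4$, and the lump joining $B$ to $A$ has mass $\sigma^2(2-\sigma^2)/4$. By Section 4.1, the theorem applies to any incoming velocities $\varepsilon u_1^->\varepsilon u_2^-$ once $\varepsilon$ is small.

The energy and momentum of two free lumps satisfy
$$
E^2-P^2=m_1^2+m_2^2+2m_1m_2\cosh({\rm artanh}\,v_1-{\rm artanh}\,v_2).
$$
By part 4, the relative rapidity is therefore reversed up to an error $O(\varepsilon^{-1}e^{-c/\varepsilon})$. The ratio $P/E$ fixes the remaining freedom. After decreasing $c$,
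$$
{\rm artanh}\,v_j^+=2\,{\rm artanh}(P/E)-{\rm artanh}(\varepsilon u_j^-)+O(e^{-c/\varepsilon}),\qquad j=1,2 .
$$
This is the relativistic law of elastic collision, up to an exponentially small error.

The final positions $X_\varepsilon^+$ obey the hard-rod law (11) up to $O(\varepsilon^2)$. The contact distance (10) reads
$$
R_0=\int_{-\infty}^\infty\left[\mathbf 1_{R>0}-\sqrt{(1-J)\Big(1+\frac{\sigma^2J}{2-\sigma^2}\Big)}\;\right]dR,\qquad J=\int_0^\infty\frac{d\xi}{\big(1+\xi+e^{2\sigma^2(1-\sigma^2)R}\,\xi^{1-\sigma^2}\big)^2}.
$$

The change of shape predicted in [4] thus occurs in exact solutions. The two lumps merge, passing within $O(\varepsilon^2)$ of the one-component kink $b=0$. They then separate forever, with the vacuum between them changed from $B_\pm$ to $B_\mp$.
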